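\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{claim}{Claim}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\gp}[1]{\langle #1\rangle}

\begin{document}
\title[The reduced $C^*$-algebra of Higman's group is MF]{The reduced $C^*$-algebra of Higman's group embeds into $\prod M_d(\C)/\bigoplus M_d(\C)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Higman's group has no non-trivial finite-dimensional representation. We prove that it can nevertheless be approximated by unitary matrices in the operator norm, and that the approximations can be chosen to converge strongly to the regular representation. Thus its reduced $C^*$-algebra is MF. The same holds for every cycle of at least four Baumslag--Solitar groups $BS(1,m)$, $m\geq2$. The generators are modelled by explicit unitaries in the group algebras of certain polygons of finite groups, and we show that these auxiliary groups are virtually special.
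\end{abstract}
\maketitle

\section{Introduction}

This paper concerns operator norm approximations of the groups
\[
H_{k,m}=\gp{a_i,\ i\in\Z/k\mid a_i^{-1}a_{i+1}a_i=a_{i+1}^m},\qquad k\geq4,\ m\geq2 .
\]
Higman's group $H_{4,2}$ has no non-trivial finite quotient \cite{Hi}. By Malcev's theorem it therefore has no non-trivial finite-dimensional representation. It is a standard test case for approximation properties of groups \cite{Th}, \cite{HJ}, \cite{KKR}.

The operator norm question is whether this group is MF, that is, whether it embeds into the unitary group of some quotient $\prod M_{d_n}(\C)/\bigoplus M_{d_n}(\C)$. There are groups that are not MF (see \cite{FSS} and its references). Approximations in the Hamming or the Hilbert--Schmidt metric do not decide the question, because they allow large errors on subspaces of small relative dimension. To our knowledge it was open even whether four unitary matrices can satisfy Higman's relations up to an arbitrarily small norm error while staying away from the identity.

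We prove that $H_{k,m}$ is MF, and in fact that $C^*_r(H_{k,m})$ is an MF algebra (Theorem \ref{main}). The latter property is known for free groups \cite{HT}, limit groups \cite{LM}, virtually special groups \cite{MT}, and certain amalgams over separable subgroups \cite{GKMP}. Full amalgamated free products, and doubles in particular, are treated in \cite{Sh}. The standard splitting of Higman's group is not a double, and its edge group is a non-abelian free group that is separable in neither factor.

Our starting point is R\u adulescu's proof \cite{Ra} that $\gp{a,b\mid ab^3a^{-1}=b^2}$ is hyperlinear. He realizes the relation in a matrix algebra up to a small norm error. He then amalgamates over a finite-dimensional abelian subalgebra, and uses the conditional expectation onto it to see that non-trivial words survive. We do this for all $k$ relations at once. The new difficulty is that the amalgamations close up into a cycle. We overcome it by choosing the finite-dimensional algebras to be group algebras of finite groups resembling wreath products. The error is absorbed in the formula for the generators, and the cycle itself becomes an exact polygon of finite groups. (Cycles of wreath products were used for a related purpose in \cite{KKR}.)

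In the last section we show that these polygons of finite groups are virtually special, so that the theorem of Magee and Thomas \cite{MT} applies to them. For $k\geq5$ this follows from Agol's theorem \cite{Ag}. For $k=4$ we use the work of Huang and Wise on finite stature \cite{HW1}, \cite{HW2}, together with a growth argument related to Martin's study of flats for Higman's group \cite{Ma}.\medskip

\emph{Definitions and Notations}: The left regular representation of a countable group $G$ is denoted by $\lambda_G$, or by $\lambda$. A unitary representation $\theta$ of $G$ is \emph{tempered} if $\|\theta(x)\|\leq\|\lambda(x)\|$ for all $x\in\C[G]$. Every representation of an amenable group is tempered, and so is every representation induced from a tempered one. The \emph{support} of $x\in\C[G]$ is the set of group elements with non-zero coefficient in $x$.

A product $v_1\cdots v_s$ in $G_1*_CG_2$, with $s\geq1$, is \emph{reduced} if its letters lie alternately in $G_1\setminus C$ and $G_2\setminus C$. Such a product is not in $C$, and it determines the coset $v_1C$. For this, and for Bass--Serre trees, see \cite{Se}.

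We write $\F$ for the free group on the letters $a_i$, $i\in\Z/k$. For $H=H_{k,m}$ we regard $\lambda_H$ also as a representation of $\F$.

\section{Norms of polynomials in unitaries}

In this section we first record two general facts about norm convergence. We then prove the main theorem, apart from one group-theoretic statement that is left to Section \ref{poly}.

\begin{definition}
A separable $C^*$-algebra is \emph{MF} \cite{BK} if it embeds into $\prod M_{d_n}(\C)/\bigoplus M_{d_n}(\C)$ for some integers $d_n$. A countable group $\Gamma$ is \emph{purely MF} if it has finite-dimensional unitary representations $\rho_j$ with $\|\rho_j(y)\|\to\|\lambda_\Gamma(y)\|$ for all $y\in\C[\Gamma]$.
\end{definition}

\begin{proposition}[\cite{MT}]\label{raag}
If a subgroup of finite index in $\Gamma$ embeds into a finitely generated right-angled Artin group, then $\Gamma$ is purely MF.
\end{proposition}

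The main theorem of \cite{MT} gives this for the Artin groups themselves. The property passes to subgroups by restriction and to overgroups of finite index by induction (see also \cite{LM}).

The next criterion is a version of the standard averaging argument for the boundary of a tree (compare \cite[\S5.2]{BO}).

\begin{proposition}\label{tree}
Let $\theta$ be a unitary representation of a countable group $G=G_1*_CG_2$ whose restrictions to $G_1$ and $G_2$ are tempered. Suppose that a projection $P$ commutes with $\theta(C)$ and satisfies
\begin{align*}
P\theta(g)P&=0\quad\text{for }g\in G_1\setminus C,\\
(1-P)\theta(g)(1-P)&=0\quad\text{for }g\in G_2\setminus C.
\end{align*}
Then $\theta$ is tempered.
\end{proposition}

\begin{proof}
Let $\varepsilon$ be the edge of the Bass--Serre tree from $gG_1$ to $gG_2$. Put $P_\varepsilon=\theta(g)P\theta(g)^{-1}$, and put $P_{\bar\varepsilon}=1-P_\varepsilon$ for the reversed edge. By hypothesis, distinct edges with the same initial vertex have orthogonal projections. Hence the projections decrease along every oriented geodesic, and so they all commute.

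A character $\chi$ of the $C^*$-algebra that they generate orients each edge, by the rule $\chi(P_\varepsilon)=1$. At most one edge then leaves each vertex. Starting at a vertex $v=v_0$, let $v_{t+1}$ be the end of the edge leaving $v_t$, or let $v_{t+1}=v_t$ if there is no such edge. For an integer $L\geq1$, let $\mu_{\chi,v}$ be the average of the point masses at $v_0,\dots,v_{L-1}$. For two adjacent starting vertices, one of the two sequences is the shift of the other. Therefore
\[
\|\mu_{\chi,v}-\mu_{\chi,v'}\|_1\leq 2\operatorname{dist}(v,v')/L .
\]

Let $f_{v,w}$ be the operator given by the Borel function $\chi\mapsto\mu_{\chi,v}(w)^{1/2}$. Let $\kappa$ be the permutation representation of $G$ on the space with orthonormal basis $(e_w)$ indexed by the vertices. The maps $W_v\xi=\sum_wf_{v,w}\xi\otimes e_w$ are isometries, and
\[
\|W_v-W_{v'}\|^2\leq2\operatorname{dist}(v,v')/L,\qquad(\theta\otimes\kappa)(g)W_v=W_{gv}\theta(g).
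\]
Thus $W_v^*(\theta\otimes\kappa)(g)W_v\to\theta(g)$ in norm as $L\to\infty$. It follows that $\|\theta(x)\|\leq\|(\theta\otimes\kappa)(x)\|$ for $x\in\C[G]$. Finally, $\theta\otimes\kappa$ is the sum of the representations induced from $\theta|_{G_1}$ and $\theta|_{G_2}$, so it is tempered.
\end{proof}

\begin{theorem}\label{main}
Let $H=H_{k,m}$, where $k\geq4$ and $m\geq2$. There are homomorphisms $U_n$ from $\F$ to finite-dimensional unitary groups such that
\[
\lim_{n\to\infty}\|U_n(x)\|=\|\lambda_H(x)\|\qquad\text{for all }x\in\C[\F].
\]
In particular $C^*_r(H)$ is MF.
\end{theorem}

\begin{proof}
There are four steps. The first two produce groups $\Gamma_n$ and unitaries in $\C[\Gamma_n]$ that almost satisfy the relations of $H$. The third locates the supports of words in these unitaries, and the fourth computes the limiting norms.\medskip

\emph{Step} I. A unitary whose shift is close to its $m$-th power.

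Fix $n\geq1$ and put $N=m^{3n}$, so that
\begin{equation}\label{size}
N>n(1+m^n)>2n .
\end{equation}
Let $A$ be the direct product of cyclic groups $\gp{g_j}$ of order $N$, indexed by $j\in\Z/N$. Let $\sigma$ be the automorphism $g_j\mapsto g_{j+1}$ of $A$. Define a subgroup of $A$, and a homomorphism on it, by
\[
E=\gp{g_0,\dots,g_n},\qquad \delta\colon E\to\Z/N,\quad\delta(g_j)=m^j\quad(0\leq j\leq n).
\]
Put $\eta_j=g_{j+1}g_j^{-m}$. Then $\eta_0,\dots,\eta_{n-1}$ lie in $\ker\delta$. Real powers of the unitary $\eta_j\in\C[A]$ are defined by functional calculus, with argument in $(-\pi,\pi]$. We set
\[
b=g_0\,\eta_0^{1/m}\,\eta_1^{1/m^2}\cdots\eta_{n-1}^{1/m^n}\in\C[E].
\]
(On the dual of $A$ this is a truncation of the usual shadowing formula for the map $z\mapsto z^m$.) The unitary $b$ has the following properties.\medskip

\noindent Property 1) $\|\sigma(b)-b^m\|\leq\pi m^{-n}$.\medskip

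\noindent Property 2) $b=g_0z$ for a unitary $z\in\C[\ker\delta]$. Hence $b^p$ is supported in $E\setminus\{1\}$ when $0<|p|<N$.\medskip

\noindent Property 3) If $m\nmid p$ and $1\leq t<N-n$, then $\sigma^{-t}(b^p)$ is supported in $A\setminus E$.\medskip

Indeed, $g_0^m\eta_0=g_1$ gives $\sigma(b)=b^m\eta_n^{1/m^n}$, which implies Property 1. The support of $b^p$ lies in $g_0^p\gp{\eta_0,\dots,\eta_{n-1}}$, on which $\delta$ is equal to $p$. This gives Property 2. In every element of this coset the exponent of $g_0$ is congruent to $p$ modulo $m$. If $m\nmid p$, then after applying $\sigma^{-t}$ the exponent of $g_{-t}$ is non-zero. This gives Property 3.\medskip

\emph{Step} II. The cyclic amalgam.

For $i\in\Z/k$ take a copy $E_i\subseteq A_i$ of $E\subseteq A$. Form the finite groups
\[
V_i=A_{i+1}\rtimes E_i,\qquad\alpha^{-1}\beta\alpha=\sigma^{\delta(\alpha)}(\beta)\quad(\alpha\in E_i,\ \beta\in A_{i+1}).
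\]
The group $V_i$ contains $E_i$ and $E_{i+1}$, and these intersect trivially. Let $\Gamma_n$ be the quotient of the free product of the $V_i$ obtained by identifying, for each $i$, the two copies of $E_i$ in $V_{i-1}$ and $V_i$.

Let $u_i\in\C[E_i]$ be the copy of $b$, and let $\varphi_n\colon\C[\F]\to\C[\Gamma_n]$ be the $*$-homomorphism with $\varphi_n(a_i)=u_i$. The kernel of $\delta$ in $E_i$ centralizes $A_{i+1}$. So Property 2 gives
\begin{equation}\label{shift}
u_i^{-1}yu_i=\sigma(y)\qquad\text{for }y\in\C[A_{i+1}].
\end{equation}
By Property 1 we obtain, in every unitary representation of $\Gamma_n$,
\begin{equation}\label{error}
\|u_i^{-1}u_{i+1}u_i-u_{i+1}^m\|\leq\pi m^{-n}.
\end{equation}

The groups $H$ and $\Gamma_n$ have parallel splittings. Let $B_i$ be the solvable group $\gp{a_i,a_{i+1}\mid a_i^{-1}a_{i+1}a_i=a_{i+1}^m}$. Put $K_1=B_0$ and $\Lambda_1=V_0$, and for $2\leq r\leq k-2$ put
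\begin{equation}\label{chain}
K_r=K_{r-1}*_{\gp{a_{r-1}}}B_{r-1},\qquad\Lambda_r=\Lambda_{r-1}*_{E_{r-1}}V_{r-1}.
\end{equation}
By induction and the normal form theorem, for $r\geq2$ the subgroup $\gp{a_0,a_r}$ of $K_r$ is free of rank two, and the subgroup $\gp{E_0,E_r}$ of $\Lambda_r$ is $E_0*E_r$.

Write $K=K_2$ and $\Lambda=\Lambda_2$. Let $K'$ and $\Lambda'$ be the copies of $K_{k-2}$ and $\Lambda_{k-2}$ with all indices increased by $2$. Comparing presentations, we get
\begin{equation}\label{split}
H=K*_FK',\qquad\Gamma_n=\Lambda*_\Phi\Lambda',
\end{equation}
where $F=\gp{a_0,a_2}$ and $\Phi=E_0*E_2$. In particular the groups in \eqref{chain} embed into $H$ and $\Gamma_n$ respectively.\medskip

\emph{Step} III. Supports of words.

Let $h\in K_r$, and suppose that a subset $S$ of $\Lambda_r$ is given for each $n$. We say that $h$ \emph{avoids} $S$ if it is represented by a word $w$ in $a_0,\dots,a_r$ such that the support of $\varphi_n(w)$ is disjoint from $S$ for all large $n$. This support is automatically contained in $\Lambda_r$.

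\begin{claim}
Let $1\leq r\leq k-2$ and $h\in K_r$.
\begin{enumerate}
\item[C1)] If $h\notin\gp{a_0}\gp{a_r}$, then $h$ avoids $E_0E_r$.
\item[C2)] If $h\notin\gp{a_r}$, then $h$ avoids $E_r$.
\item[C3)] If $r\geq2$ and $h\notin\gp{a_0,a_r}$, then $h$ avoids $\gp{E_0,E_r}$.
\end{enumerate}
For $r=1$, C1 and C2 also hold with the indices $0$ and $1$ interchanged.
\end{claim}

By cyclic symmetry the claim will also apply to every $B_i$ and to $K'$.

Note first that C1 implies C2. Indeed, the only elements left to consider are $a_0^sa_r^t$ with $s\neq0$. By Property 2, $u_0^su_r^t$ is supported in $(E_0\setminus\{1\})E_r$ for large $n$, and this set is disjoint from $E_r$.

Let $r=1$. An element of $B_0\cong\Z[1/m]\rtimes\Z$ outside $\gp{a_0}\gp{a_1}$ has the form $a_0^s\cdot a_0^ta_1^pa_0^{-t}$, with $t\geq1$ and $m\nmid p$. By \eqref{shift}, the image of this word is $u_0^s\,\sigma^{-t}(u_1^p)$. By Property 3 it is supported in $E_0(A_1\setminus E_1)$ for large $n$, and this set is disjoint from $E_0E_1$. This proves C1. Taking inverses gives C1 with the indices interchanged, and the interchanged C2 follows as above.

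Now let $r\geq2$, and assume the claim for smaller values of $r$. Put $C=\gp{a_{r-1}}$, and let $h\notin\gp{a_0,a_r}$. Choose $f\in\gp{a_0,a_r}$ so that $f^{-1}h$ has the least possible length in the amalgam \eqref{chain}. The image of a word in $a_0,a_r$ is supported in $\gp{E_0,E_r}$. So for C3 it is enough to show that $f^{-1}h$ avoids this group.

If $f^{-1}h\in C$, then it is a non-zero power of $a_{r-1}$. Its image is supported in $E_{r-1}\setminus\{1\}$ for large $n$, and this set is disjoint from $\gp{E_0,E_r}$.

Otherwise $f^{-1}h$ is a reduced product $v_1\cdots v_s$. By minimality, $v_1\notin\gp{a_0}C$ if $v_1\in K_{r-1}$, and $v_1\notin\gp{a_r}C$ if $v_1\in B_{r-1}$. Choose a word for $v_1$ by C1, and words for the other $v_j$ by C2. For large $n$, every element in the support of the resulting product is then a reduced product $\gamma_1\cdots\gamma_s$ in $\Lambda_{r-1}*_{E_{r-1}}V_{r-1}$ with
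\[
\gamma_1\notin E_0E_{r-1}\cup E_rE_{r-1}.
\]
Every non-trivial element of $\gp{E_0,E_r}$ is a reduced product whose first letter lies in $E_0$ or $E_r$. Hence $\gamma_1\cdots\gamma_s\notin\gp{E_0,E_r}$, and C3 is proved.

It remains to check C1 for $h\in\gp{a_0,a_r}$. By Property 2, for large $n$ the image of the reduced word for $h$ is supported on reduced words of $E_0*E_r$ with the same pattern of syllables. These do not lie in $E_0E_r$ unless $h\in\gp{a_0}\gp{a_r}$. The claim follows.\medskip

\emph{Step} IV. We show that
\begin{equation}\label{limit}
\lim_{n\to\infty}\|\lambda_{\Gamma_n}(\varphi_n(x))\|=\|\lambda_H(x)\|\qquad\text{for all }x\in\C[\F].
\end{equation}

Fix a free ultrafilter $\omega$ on $\mathbb N$. A bounded sequence of operators on the spaces $\ell^2(\Gamma_n)$ acts on their Hilbert space ultraproduct, and its norm there is the limit of the norms along $\omega$. By \eqref{error}, the sequences $(\lambda(u_i))_n$ define a unitary representation $\theta$ of $H$. It is enough to prove that $\theta$ is tempered and contains $\lambda_H$.

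Let $G_1*_CG_2$ be one of the splittings of $K_r$ or $H$ in \eqref{chain} and \eqref{split}. Let $L=L_1*_DL_2$ be the parallel splitting of a subgroup of $\Gamma_n$. Every element of $C$ is represented by a word whose image is supported in $D$. By C2 and C3, every element of $G_j\setminus C$ is represented by a word whose image is supported in $L_j\setminus D$ for large $n$.

Let $Y_0\subseteq L$ consist of the reduced products whose first letter is in $L_2\setminus D$. Let $Y=Y_0Z$, where $Z$ is a set of representatives for the cosets $L\gamma$ in $\Gamma_n$. Then $DY=Y$, and
\begin{align*}
\gamma Y\cap Y&=\varnothing\quad\text{for }\gamma\in L_1\setminus D,\\
\gamma(\Gamma_n\setminus Y)&\subseteq Y\quad\text{for }\gamma\in L_2\setminus D.
\end{align*}
Hence the sequence of projections onto $\ell^2(Y)$ defines a projection $P$ with the properties required in Proposition \ref{tree}.

The restriction of $\theta$ to each $B_i$ is tempered, since $B_i$ is amenable. By Proposition \ref{tree} and induction on $r$, so is its restriction to each $K_r$, and likewise to $K'$. One more application, to \eqref{split}, shows that $\theta$ is tempered.

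Now let $h\in H\setminus\{1\}$. If $h\notin F$, write it as a reduced product in $K*_FK'$ and choose words for the letters by C3. If $h\in F$, take its reduced word and use Property 2. In both cases we obtain a word $w$ such that $1$ is not in the support of $\varphi_n(w)$ for large $n$. So the unit vector $\xi$ given by the point masses at the identity satisfies $\gp{\theta(h)\xi,\xi}=0$. Thus $\theta$ contains $\lambda_H$, and \eqref{limit} is proved.

By Proposition \ref{special} below and Proposition \ref{raag}, each $\Gamma_n$ is purely MF. Enumerate the elements of $\C[\F]$ with coefficients in $\mathbb Q(\sqrt{-1})$ as $x_1,x_2,\dots$. Choose a finite-dimensional unitary representation $\rho_n$ of $\Gamma_n$ such that
\[
\bigl|\,\|\rho_n(\varphi_n(x_l))\|-\|\lambda_{\Gamma_n}(\varphi_n(x_l))\|\,\bigr|<1/n\qquad\text{for }l\leq n.
\]
By \eqref{limit} and approximation in the $\ell^1$-norm, the maps $U_n=\rho_n\circ\varphi_n$ have the required property. The assignment $\lambda_H(x)\mapsto(U_n(x))_n$ is then well defined and isometric modulo null sequences, and it extends to an embedding of $C^*_r(H)$.
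\end{proof}

\begin{corollary}
Let $H=H_{k,m}$, where $k\geq4$ and $m\geq2$.
\begin{enumerate}
\item[(a)] The group $H$ is MF. More precisely, $\|U_n(w)-1\|$ tends to $0$ if $w\in\F$ is trivial in $H$, and to $2$ otherwise.
\item[(b)] The semigroup $\operatorname{Ext}(C^*_r(H))$ is not a group.
\item[(c)] Higman's group is not stable in the operator norm: it has approximate representations that are not close to representations.
\end{enumerate}
\end{corollary}

\begin{proof}
By \eqref{chain} and \eqref{split}, $H$ is torsion-free. So $\|\lambda(h)-1\|=2$ for $h\neq1$, which gives (a). Since $H$ contains $F$, it is not amenable, and $C^*_r(H)$ is not quasidiagonal by Rosenberg's theorem. For a separable unital MF algebra that is not quasidiagonal, $\operatorname{Ext}$ is not a group (see \cite{HT}, \cite{BO}). This gives (b). Part (c) follows from (a), since all finite-dimensional representations of $H_{4,2}$ are trivial.
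\end{proof}

\section{Polygons of finite groups}\label{poly}

In this section $n$ is fixed and $\Gamma=\Gamma_n$ is the group of Step II. We prove the statement that was used at the end of Step IV.

\begin{definition}
An action on a tree has \emph{finite stature} if the following holds for every vertex or edge $z$. The infinite subgroups that occur as pointwise stabilizers of subtrees containing $z$ form finitely many conjugacy classes in the stabilizer of $z$.
\end{definition}

In the terminology of \cite{HW1}, this is finite stature with respect to the vertex groups and with respect to the edge groups. We need the following two results.

\begin{theorem}[Huang--Wise]\label{HW}
Let $G$ be the fundamental group of a finite graph of groups, and suppose that its action on the Bass--Serre tree has finite stature.
\begin{enumerate}
\item[(a)] \cite[Theorem 1.3]{HW1} If the vertex groups are hyperbolic and virtually compact special, and the edge groups are quasiconvex in them, then $G$ is residually finite.
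\item[(b)] \cite{HW2} Suppose that the graph of groups comes from a splitting of a compact nonpositively curved cube complex $X$ as a graph of nonpositively curved cube complexes. If the vertex groups are hyperbolic, then $X$ is virtually special.
\end{enumerate}
\end{theorem}

Until the end of the proof of Proposition \ref{stature}, assume that $k=4$. Then
\[
\Gamma=\Lambda*_\Phi\Lambda',\qquad\Lambda=V_0*_{E_1}V_1,\qquad\Lambda'=V_2*_{E_3}V_3,\qquad\Phi=E_0*E_2 .
\]
Let $\mathcal T$ be the Bass--Serre tree of the first of these splittings. Its edges are the cosets $\psi\Phi$. We will compare stabilizers in $\mathcal T$ with rectangular diagrams over $H=H_{4,m}$.

In $H$ we have $F=\gp{a_0,a_2}$, and we put $F^*=\gp{a_1,a_3}$. No non-zero power of $a_1$ or $a_3$ lies in $F$. So \eqref{split} shows that $F^*$ is free on $a_1,a_3$, and that $F\cap F^*=\{1\}$. Let $\mathcal D$ be the finite set of elements of $F\cup F^*$ whose reduced word has at most $2n+1$ syllables, all with exponents in $[-n,n]$.

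\begin{definition}\label{rect}
A \emph{weighted rectangle} is a finite rectangular grid, with edges directed rightwards and upwards, in which each edge has a \emph{type} in $\Z/4$ and an integer \emph{weight}, subject to the following conditions. Horizontal edges have type $0$ or $2$, vertical edges have type $1$ or $3$, and opposite sides of a cell have the same type. In a cell with types $i$ and $i+1$, the two sides of type $i$ have the same weight $q$. The weights $p,p'$ of the sides of type $i+1$, at the initial and terminal ends of the sides of type $i$, satisfy $p'=m^qp$.

The rectangle is \emph{bounded} if, along any segment of any grid line, the weights of the edges of any one type have sum in $[-n,n]$.
\end{definition}

We read an edge of type $i$ and weight $p$ as $a_i^p$. The boundary of each cell is then a relation in $H$.

\begin{lemma}\label{thin}
In a bounded weighted rectangle, either the bottom side or the left side represents an element of $\mathcal D$.
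\end{lemma}

\begin{proof}
If one vertical edge in a row of cells has weight zero, then all of them do, and the top and bottom of that row carry the same weights. Such a row can be collapsed. Two adjacent rows of the same type can be merged, by adding the weights of their vertical edges. The same operations apply to columns. They preserve the conditions of Definition \ref{rect}, including boundedness, and they preserve the elements represented by the sides.

If all rows or all columns disappear, then one of the two elements is trivial and we are done. Otherwise we reach a rectangle in which types alternate along each grid line, and all weights are non-zero and of absolute value at most $n$. Its sides are reduced words.

An edge of type $i$ that is not on the boundary now lies in a cell with types $i$ and $i+1$. Let $q$ be its weight. The two sides of that cell that meet it have non-zero integer weights $p$ and $m^qp$. One of these has absolute value at least $m^{|q|}>|q|$. So from any edge not on the boundary we can step to an adjacent edge whose weight has larger absolute value.

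Suppose that both side lengths are at least $2n+2$. Start with an edge at a vertex whose distance from the boundary is at least $n+1$. We can then make $n$ steps, and we reach a weight of absolute value greater than $n$. This is a contradiction, so one of the side lengths is at most $2n+1$.
\end{proof}

Each coset $\psi\Phi$ is the set of edges of a locally finite tree $T(\psi\Phi)$, whose vertices are the cosets of $E_0$ and $E_2$ contained in $\psi\Phi$. Let $Q$ be an infinite subgroup of $\psi\Phi\psi^{-1}$. As $\Phi$ is virtually free, $Q$ contains elements of infinite order, and these act hyperbolically on $T(\psi\Phi)$. The union of their axes is the minimal $Q$-invariant subtree. It has no leaves. When $Q\subseteq\Phi$, we denote the minimal subtree in $T(\Phi)$ by $T_Q$.

\begin{lemma}\label{orbits}
There is a constant $M$, depending only on $m$ and $n$, with the following property. Let $\Phi=\Phi_0,\Phi_1,\dots,\Phi_R$ be the consecutive edges of a geodesic in $\mathcal T$, and suppose that its pointwise stabilizer $Q$ is infinite. Then $Q$ has at most $M$ orbits on the edges of $T_Q$.
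\end{lemma}

\begin{proof}
Suppose that $\Phi_{t-1}$ and $\Phi_t$ lie in a common coset $\psi\Lambda$. Consider the maps
\[
x\mapsto xE_1,\qquad xE_0\mapsto xV_0,\qquad xE_2\mapsto xV_1
\]
from $T(\Phi_{t-1})$ and from $T(\Phi_t)$ to the Bass--Serre tree of $\psi\Lambda\psi^{-1}$. They are $Q$-equivariant. They are locally injective, hence injective, because $E_0\cap E_1=E_2\cap E_1=\{1\}$. So they carry the two minimal subtrees of $Q$ onto the same subtree. We obtain an isomorphism between these two minimal subtrees. It preserves the types of the vertices, and it sends each edge $x$ to an edge $x\beta$ with $\beta\in E_1\setminus\{1\}$. For a coset of $\Lambda'$ the same holds with $E_3$ in place of $E_1$.

Thus each edge $x$ of $T_Q$ determines a sequence $x=x_0,x_1,\dots,x_R$ with $x_t\in\Phi_t$. The elements $x_{t-1}^{-1}x_t$ lie alternately in $E_1\setminus\{1\}$ and $E_3\setminus\{1\}$. Call the sequence $(x_{t-1}^{-1}x_t)_{t=1}^R$ the \emph{profile} of $x$. If $x$ and $x'$ have the same profile, then $x'x^{-1}$ sends each $x_t$ to $x'_t$, and so it belongs to $Q$. It is therefore enough to bound the number of profiles. We may assume that $R\geq2$.

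Fix an edge $x$ of $T_Q$, and let $x'$ be any other edge. Choose a bi-infinite geodesic of $T_Q$ that passes through $x$ and then through $x'$. The sequences determined by its edges are the vertical lines of a grid, with horizontal levels $0,\dots,R$. Label the grid edge from $y$ to $y'$ by $y^{-1}y'$, and give it type $i$ if the label lies in $E_i$. All labels are non-trivial. The types alternate between $0$ and $2$ horizontally, and between $1$ and $3$ vertically.

A cell with types $i$ and $i+1$ gives an equation $\alpha\beta'=\beta\alpha'$ in $V_i$, with $\alpha,\alpha'\in E_i$ and $\beta,\beta'\in E_{i+1}$. Hence
\begin{equation}\label{cell}
\alpha'=\alpha,\qquad\beta'=\sigma^{\delta(\alpha)}(\beta).
\end{equation}
For $\beta\in E\setminus\{1\}$, let $\nu(\beta)\in[0,n]$ be the least $j$ such that $g_j$ occurs in $\beta$. Both $\beta$ and $\beta'$ involve only $g_0,\dots,g_n$, and $N>2n$. So \eqref{cell} shows that $\beta'$ is obtained by adding the integer
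\begin{equation}\label{weight}
q=\nu(\beta')-\nu(\beta)\in[-n,n]
\end{equation}
to all indices occurring in $\beta$, and that $q$ represents $\delta(\alpha)$.

Every edge of type $i$, except possibly the horizontal edges on levels $0$ and $R$, lies in a cell with types $i$ and $i+1$. Define its weight to be the integer in $[-n,n]$ that represents the value of $\delta$ on its label.

Consider a cell between levels $1$ and $R-1$, with weights $q,p,p'$ for $\alpha,\beta,\beta'$. The definition of $\delta$ gives $p'\equiv m^qp$ modulo $N$ if $q\geq0$, and $p\equiv m^{-q}p'$ if $q<0$. By \eqref{size} these congruences are equalities. Hence the part of the grid between levels $1$ and $R-1$, and between the vertical lines of $x$ and $x'$, is a weighted rectangle.

This rectangle is bounded. To see this, take one of its grid lines and one of the two types $i$ on that line. In the whole grid, one of the two adjacent bands of cells has transverse edges of type $i+1$. As we move along that band, $\nu$ of the transverse label changes by the weight \eqref{weight} at each edge of type $i$. By \eqref{cell}, it does not change at the edges of type $i+2$. So every partial sum of the weights of type $i$ is a difference of two values of $\nu$.

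For $1\leq t\leq R-1$, let $z_t\in F$ be the element read along level $t$ of the rectangle. Let $w_t,w'_t\in F^*$ be the elements read along its left and right sides, from level $1$ to level $t$. The $w_t$ depend only on $x$. In $H$ we have
\[
w_t^{-1}z_1=z_t(w'_t)^{-1}.
\]
Since $F\cap F^*=\{1\}$, the element $z_t$ is determined by $z_1$ and $w_t$.

By \eqref{cell}, the $t$-th entry of the profile of $x'$ is obtained from that of $x$ by applying $\sigma^{d_t}$, for an integer $d_t\in[-n,n]$. If this entry has type $i+1$, then $d_t$ is the exponent sum of $a_i$ in $z_{t^*}$, where $t^*=\max(1,t-1)$. We distinguish two cases.

Suppose that some $w_t$ is not in $\mathcal D$. By Lemma \ref{thin}, applied between levels $1$ and $t$, we have $z_1\in\mathcal D$ for every $x'$. Since $z_1$ determines all the $d_t$, there are at most $|\mathcal D|$ profiles.

Suppose that all the $w_t$ are in $\mathcal D$. For a given $x'$, the number $d_t$ depends only on $w_{t^*}$ and on the parity of $t$. So there are at most $(2n+1)^{2|\mathcal D|}$ profiles.
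\end{proof}

\begin{proposition}\label{stature}
For $k=4$, the action of $\Gamma$ on $\mathcal T$ has finite stature.
\end{proposition}

\begin{proof}
Let $\mathcal Q$ be the family of groups $Q$ as in Lemma \ref{orbits} for which $T_Q$ contains the edge $1$. For such a $Q$, choose a subtree $S_Q$ of $T_Q$ that contains the edge $1$ and exactly one edge from each orbit. Its translates cover $T_Q$, so $Q$ is generated by those of its elements $\gamma$ for which $\gamma S_Q$ meets $S_Q$. Since $S_Q$ has at most $M$ edges and $T(\Phi)$ is locally finite, all these elements lie in a fixed finite subset of $\Phi$. Hence $\mathcal Q$ is finite.

Now let $S$ be a subtree of $\mathcal T$ that contains the edge $\Phi$ and has infinite pointwise stabilizer $Q_S$. After translating $S$ by an element of $\Phi$, we may assume that $T_{Q_S}$ contains the edge $1$. The group $Q_S$ is the intersection of the pointwise stabilizers of the geodesics from $\Phi$ to the edges of $S$. Each of these stabilizers contains $Q_S$, and therefore belongs to $\mathcal Q$. So there are finitely many possibilities for $Q_S$ up to conjugacy in $\Phi$.

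This is the required condition at an edge. The condition at a vertex follows, because the stabilizer of a vertex acts transitively on the edges at that vertex.
\end{proof}

\begin{proposition}\label{special}
For all $k\geq4$, a subgroup of finite index in $\Gamma$ embeds into a finitely generated right-angled Artin group.
\end{proposition}

\begin{proof}
The fundamental group of a compact special cube complex embeds into a finitely generated right-angled Artin group \cite{HaW}. So it is enough to show that $\Gamma$ is virtually such a fundamental group.

Suppose that $k\geq5$. By definition $\Gamma$ is the fundamental group of a $k$-gon of finite groups, with vertex groups $V_i$, edge groups $E_i$ and trivial face group. Since $E_i\cap E_{i+1}=\{1\}$, the vertex links of the local developments are simple bipartite graphs. They therefore have girth at least four. Give the polygon the metric of a regular right-angled hyperbolic $k$-gon. By \cite[II.12.28]{BH}, $\Gamma$ acts properly and cocompactly on a CAT($-1$) polygonal complex, and so it is hyperbolic. Dividing each polygon into $k$ squares gives a CAT(0) square complex. By Agol's theorem \cite[Theorem 1.1]{Ag}, a hyperbolic group acting properly and cocompactly on a CAT(0) cube complex is virtually the fundamental group of a compact special cube complex.

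Suppose that $k=4$. The groups $\Lambda$ and $\Lambda'$ are amalgams of finite groups, so they are virtually free, and their finitely generated subgroup $\Phi$ is quasiconvex. By Proposition \ref{stature} and Theorem \ref{HW}(a), $\Gamma$ is residually finite. Choose a normal subgroup $\Gamma'$ of finite index that meets every $V_i$ trivially.

Take the Bass--Serre trees associated with the cosets of $\Lambda$ and $\Lambda'$. For each coset $\psi\Phi$, attach $T(\psi\Phi)\times[0,1]$ to the trees of $\psi\Lambda$ and $\psi\Lambda'$ by the embeddings in the proof of Lemma \ref{orbits}. The result is a simply connected square complex on which $\Gamma'$ acts freely and cocompactly. The quotient $X$ is a finite graph of finite graphs with locally injective attaching maps. Thus $X$ is nonpositively curved, its vertex groups are finitely generated and free, and its Bass--Serre tree is $\mathcal T$.

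Pointwise stabilizers in $\Gamma'$ are the intersections with $\Gamma'$ of pointwise stabilizers in $\Gamma$. Each conjugacy class under a vertex or edge stabilizer of $\Gamma$ splits into finitely many classes under the corresponding stabilizer in $\Gamma'$. Hence the action of $\Gamma'$ on $\mathcal T$ also has finite stature, and $X$ is virtually special by Theorem \ref{HW}(b).
\end{proof}

\begin{remark}
The norm error \eqref{error} is explicit, but our argument gives no explicit bound on the dimensions of the matrices $U_n(a_i)$. It also leaves open whether the full group $C^*$-algebra of Higman's group is MF.
\end{remark}

\end{document}
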